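\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theo}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{question}[proposition]{Question}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem*{hypotheses*}{Standing hypotheses (SH)}

\title[Bishop-type operators without hyperinvariant subspaces]
{Bishop-type operators with one stopping point and no hyperinvariant subspace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a negative answer to the hyperinvariant subspace problem for
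Bishop-type operators $u\mapsto w\cdot u(\cdot+\alpha)$ acting on scalar
functions on the circle. For every irrational $\alpha$ there is a $C^\infty$
weight $w$, positive except at one point, for which the operator has no
nontrivial closed hyperinvariant subspace in any $L^p$, $1\le p<\infty$.
There are also continuous examples for which $\log w$ is as nearly integrable
as we wish, and examples arbitrarily close in norm to Bishop's original
operator. The proof compares the Birkhoff sums of the non-integrable function
$-\log w$ along pairs of orbits.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In the 1950s Errett Bishop proposed a very concrete candidate for an operator
without invariant subspaces. It acts on $L^2[0,1)$ by
\[u(x)\longmapsto x\,u(\{x+\alpha\}),\]
with $\alpha$ irrational. Davie \cite{Da} showed that, unless $\alpha$ is a
Liouville number, this operator even has a nontrivial \emph{hyperinvariant}
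subspace, that is, a closed subspace preserved by every bounded operator
commuting with it.

Replacing the factor $x$ by another bounded weight gives the
\emph{Bishop-type operators}. MacDonald \cite{Ma} extended Davie's theorem to
a class of weights which contains the analytic ones. Flattot \cite{Fl}, and
then Chamizo, Gallardo-Guti\'errez, Monsalve-L\'opez and Ubis \cite{CGMU},
reached some Liouville angles. The restriction on the angle has just been
removed for Bishop's operators by Gallardo-Guti\'errez and Monsalve L\'opez
\cite{GM}, and independently by Tcaciuc \cite{Tc}, who treats all $L^p$ with
$1\le p<\infty$ and more general weights. This leaves the question of whether
any restriction on the \emph{weight} is needed.

On the negative side, OpenAI \cite{O1} recently constructed a Hilbert space
operator without hyperinvariant subspaces. M\"uller and Tomilov \cite{MT} gave
a version over an irrational rotation, which acts on the vector-valued space
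$L^2(\T,\ell^2(\Z))$. The companion paper \cite{O2} produces, for each angle,
a continuous weight with one zero whose weighted rotation has no invariant
projection in the hyperfinite $\mathrm{II}_1$ factor. If $T$ is the Bishop-type
operator with that weight, this is a statement about the direct integral
$\int^\oplus_{|z|=1}zT\,dz$. It does not decide the question for $T$, since a
hyperinvariant subspace of $T$ gives a constant field of projections, which
does not belong to the factor. Hilbert space operators with no invariant
subspace at all have also been reported (see \cite{Qu} and its references).
To our knowledge, none of these examples is of Bishop type.

\subsection*{Statement of the problem and main results}

Let $\T=\R/\Z$. Given an irrational $\alpha$ and $w\in L^\infty(\T)$, put
\[T_wu(x)=w(x)\,u(x+\alpha).\]
The problem is whether every nonzero $T_w$ has a nontrivial hyperinvariant
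subspace. We say that $T_w$ has a \emph{transitive commutant} if, for every
$1\le p<\infty$, its only hyperinvariant subspaces in $L^p(\T)$ are $\{0\}$
and $L^p(\T)$.

Our first result answers the problem in the negative for every angle. One zero
of the weight, which we think of as a stopping point, is enough.

\begin{theo}\label{ThSmooth}
For every irrational $\alpha$ there is $w\in C^\infty(\T)$, with $w(0)=0$ and
$w>0$ elsewhere, such that $T_w$ has a transitive commutant.
\end{theo}

No such example can have $\log w\in L^1$ (see Remark~\ref{RemHS}). The second
result shows that this integrability condition cannot be weakened. It applies
for instance to $\Phi(t)=t/\log(e+t)$.

\begin{theo}\label{ThSharp}
Let $\Phi:[0,\infty)\to[0,\infty)$ be nondecreasing, with $\Phi(t)/t\to0$ as
$t\to\infty$. For every irrational $\alpha$ there is a continuous
$w:\T\to[0,1]$, vanishing only at $0$, such that
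$\int_\T\Phi(|\log w|)<\infty$ and $T_w$ has a transitive commutant.
\end{theo}

Finally, each of Bishop's own operators is a norm limit of counterexamples
with the same angle.

\begin{theo}\label{ThBishop}
For every irrational $\alpha$ and every $0<\delta<1$ there is a Borel weight
$w$, with $w(x)=x$ on $[\delta,1)$ and $0\le w\le\delta$ on $[0,\delta)$, such
that $T_w$ has a transitive commutant.
\end{theo}

The method comes from the work of Andersson and Guih\'eneuf \cite{AG} on
irrational flows with stopping points, continued in \cite{KS}. They reduce
their problem to a comparison of the Birkhoff sums of a non-integrable function
at two points $x$ and $x-\beta$, and we borrow two of their observations. The
first is that one close return to the singularity can outweigh the whole sum
that precedes it \cite[\S7]{AG}. The second is that the comparison can be
controlled at all scales when the translation is a rapid limit of points of the
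forward orbit of $0$. At each scale it then acts as a time shift followed by a
tiny displacement \cite[\S9]{AG}.

We apply this to $f=-\log w$. We arrange that, for many pairs $(x,y)$, the
close returns of $y$ weigh more than those of $x$ in the future, and less in
the past. Each such pair gives a rapidly decaying intertwiner between the
weighted shifts along the two orbits. The idea of enlarging a commutant by
intertwining shifts over different base points is that of \cite{O1}. Here the
intertwiners are summable, so that they can be integrated into bounded
operators on the scalar space $L^p(\T)$. A hyperinvariant subspace then yields
a convolution equation, which the dominant returns make unsolvable. This last
step is in the spirit of Domar's work on weighted shifts \cite{Do}. The proofs
do not rely on the theorems of any of these papers.

\begin{remark}\label{RemHS}
We recall why $T_w$ has a nontrivial hyperinvariant subspace in $L^2$ when
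$\log|w|\in L^1$. We claim no novelty for this (compare \cite{GM,Tc}) and do
not use it below. The operator $\int^\oplus zT_w\,dz$ belongs to the
$\mathrm{II}_1$ factor $L^\infty(\T)\rtimes\Z$. Its Brown measure is rotation
invariant, and has no atom at $0$ because its Fuglede--Kadison determinant
$\exp\int\log|w|$ is positive. By Haagerup and Schultz
\cite[Theorem~1.1]{HS}, it has a nontrivial hyperinvariant projection
$\int^\oplus P_z\,dz$ in the factor. Almost every $P_z$ is hyperinvariant for
$T_w$, and if almost all of them were trivial the projection would be central.
\end{remark}

Our argument uses the whole commutant, and it does not settle the following.

\begin{question}
Does every Bishop-type operator have a nontrivial closed invariant subspace?
\end{question}

\subsection*{Outline of the paper}

Section~\ref{SecCrit} gives a criterion for a transitive commutant in terms of
Birkhoff sums. Section~\ref{SecRot} recalls what we need about returns of a
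rotation to a small interval. In Section~\ref{SecCoupl} we construct the pairs
$(x,y)$. In Section~\ref{SecWeight} we construct the weights and prove the
three theorems.

\section{Hyperinvariant subspaces and Birkhoff sums}\label{SecCrit}

\subsection{Definitions and notation}

We write $\Leb$ for Lebesgue measure on $\T$, and $\|x\|$ for the distance
from $x$ to $\Z$. The Birkhoff sums of a function $h$ are defined for all
$n\in\Z$ by
\[S_0h=0,\qquad S_{n+1}h(x)-S_nh(x)=h(x+n\alpha).\]
In particular $S_nh(x)$ is nondecreasing in $n$ when $h\ge0$. We compare two
orbits by means of
\[\Theta_nh(x,y)=S_nh(y)-S_nh(x).\]
Splitting $S_{n+k}h(x)$ in two ways gives
\begin{equation}\label{EqShift}
\Theta_nh(x,x+k\alpha)=S_kh(x+n\alpha)-S_kh(x).
\end{equation}

\begin{hypotheses*}
The angle $\alpha$ is irrational and $w=e^{-f}$, where $f:\T\to[0,\infty]$ is
Borel and finite almost everywhere.
\end{hypotheses*}

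\begin{definition}
A pair $(x,y)\in\T^2$ is \emph{dominated} if $f$ is finite along both orbits
and there are arbitrarily long finite intervals $I\subset\Z$ containing $0$,
each with a number $H\ge\#I$, such that
\begin{align}
|S_nf(x)|,\ |S_nf(y)|&\le H &&\text{for } n\in I,\label{EqIn}\\
\Theta_nf(x,y)&\ge 12H+4\log(1+|n|) &&\text{for } n\notin I.\label{EqOut}
\end{align}
A \emph{partial coupling} is a positive Borel measure on $\T^2$ whose two
marginals are at most $\Leb$.
\end{definition}

\subsection{A criterion for a transitive commutant}

\begin{proposition}\label{PropCrit}
Assume (SH). If some nonzero partial coupling is carried by dominated pairs,
then $T_w$ has a transitive commutant.
\end{proposition}

Fix $1\le p<\infty$ and let $p'$ be the conjugate exponent. We use the pairing
$\langle u,v\rangle=\int uv$. Given Borel functions $u\in L^p$, $v\in L^{p'}$
and a pair $(x,y)$, put
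\begin{equation}\label{EqAB}
a_n=e^{-S_nf(y)}u(y+n\alpha),\qquad b_n=e^{S_nf(x)}v(x+n\alpha).
\end{equation}

\begin{lemma}\label{LemComm}
Let $\nu$ be a partial coupling and $c$ a constant such that
$e^{-\Theta_nf}\le c(1+|n|)^{-4}$ for all $n$, $\nu$-almost everywhere. For
every bounded Borel function $g$ on $\T^2$ there is a bounded operator $C_g$
on $L^p(\T)$ which commutes with $T_w$ and satisfies
\[\langle C_gu,v\rangle=\int g\sum_{n\in\Z}a_nb_n\,d\nu .\]
\end{lemma}

\begin{proof}
By H\"older's inequality and the bound on the marginals,
\begin{equation}\label{EqHolder}
\int|a_nb_n|\,d\nu\le c(1+|n|)^{-4}\|u\|_p\|v\|_{p'} .
\end{equation}
Push the measure $g\,e^{-\Theta_nf}u(y+n\alpha)\,d\nu(x,y)$ forward by
$(x,y)\mapsto x+n\alpha$. The result is absolutely continuous, and by
\eqref{EqHolder} its density has $L^p$ norm at most
$c\|g\|_\infty(1+|n|)^{-4}\|u\|_p$. Let $C_gu$ be the sum of these densities.

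The transpose of $T_w$ is $T_w'v(x)=w(x-\alpha)v(x-\alpha)$. Replacing $u$ by
$T_wu$ changes $a_n$ into $a_{n+1}$, and replacing $v$ by $T_w'v$ changes
$b_n$ into $b_{n-1}$. Since $\sum a_{n+1}b_n=\sum a_nb_{n-1}$, we get
$\langle C_gT_wu,v\rangle=\langle C_gu,T_w'v\rangle$.
\end{proof}

\begin{lemma}\label{LemConv}
Let $u,v\in L^1(\T)$ be nonzero. There is a set $X\subset\T$ of full measure
such that no dominated pair $(x,y)\in X\times X$ satisfies
\begin{equation}\label{EqConv}
\sum_{n\in\Z}a_{n+m}b_n=0\qquad\text{for all } m\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Choose $\eta>0$ such that $\{|u|>\eta\}$ and $\{|v|>\eta\}$ have positive
measure. Let $X$ be the set of points at which Birkhoff's theorem holds, in
both time directions, for $|u|$, $|v|$ and the indicators of these two sets.
Suppose that $(x,y)\in X\times X$ is dominated and satisfies \eqref{EqConv}.
There is $C$ such that
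\[|u(y+n\alpha)|,\ |v(x+n\alpha)|\le C(1+|n|)\qquad(n\in\Z).\]
Take $I$ and $H$ as in \eqref{EqIn} and \eqref{EqOut}, with $N=\#I$ large, and
set
\[\hat a(z)=\sum_{n\in I}a_nz^n,\qquad \hat b(z)=\sum_{n\in I}b_nz^{-n},
\qquad \hat a(z)\hat b(z)=\sum_{|m|<N}c_mz^m .\]
We estimate this product on the circle of radius $\rho=e^{12H/N}$.

\emph{Upper bound.} By \eqref{EqIn}, $|c_m|\le C^2N^3e^{2H}$ for all $m$. Now
let $0\le m<N$. By \eqref{EqConv}, $-c_m$ is the sum of the terms $a_{n+m}b_n$
for which at least one index $t\in\{n,n+m\}$ lies outside $I$. Since $f\ge0$,
we have $S_{n+m}f(y)-S_nf(x)\ge\Theta_tf(x,y)$. By \eqref{EqOut}, such a term
therefore has modulus at most
\[C^2N(1+|t|)^2e^{-\Theta_tf(x,y)}\le C^2N(1+|t|)^{-2}e^{-12H}.\]
Each $t$ occurs at most twice, so $|c_m|\le6C^2Ne^{-12H}$. As $\rho\ge1$ and
$\rho^N=e^{12H}$, we obtain
\begin{equation}\label{EqUpper}
\max_{|z|=\rho}|\hat a(z)\hat b(z)|\le C^2N^4e^{2H}+6C^2N^2\le7C^2N^4e^{2H}.
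\end{equation}

\emph{Lower bound.} The Mahler measure
$\mathcal M(h)=\exp\int_0^1\log|h(\rho e^{2\pi it})|\,dt$ is multiplicative.
Jensen's formula and the expression of coefficients in terms of roots give
Mahler's inequalities
\[|a_k|\rho^k\le2^N\mathcal M(\hat a),\qquad
|b_n|\rho^{-n}\le2^N\mathcal M(\hat b)\qquad(k,n\in I).\]
In any subinterval $I'$ of $[-N,N]$, the number of $k$ with
$|u(y+k\alpha)|>\eta$ is $\#I'\cdot\Leb\{|u|>\eta\}+o(N)$, uniformly in $I'$.
So for large $N$ there is such a $k$ in the last quarter of $I$. Likewise there
is $n$ in the first quarter of $I$ with $|v(x+n\alpha)|>\eta$. Then
$k-n\ge N/2$, and by \eqref{EqIn}
\[\mathcal M(\hat a\hat b)\ge4^{-N}\eta^2e^{-2H}\rho^{N/2}=4^{-N}\eta^2e^{4H}.\]
Comparing with \eqref{EqUpper} and using $H\ge N$, we find
$\eta^2(e^2/4)^N\le7C^2N^4$. This fails for large $N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropCrit}]
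Let $\nu$ be the partial coupling. The function
$\sup_n(1+|n|)^4e^{-\Theta_nf}$ is finite at every dominated pair. Restricting
$\nu$ to a set of positive measure on which it is bounded, we may apply
Lemma~\ref{LemComm}.

Suppose that $E\subset L^p$ is a nontrivial hyperinvariant subspace. Choose a
nonzero $u\in E$ and a nonzero $v\in L^{p'}$ which annihilates $E$. For every
bounded Borel $g$ and every $m\ge0$,
\[0=\langle C_gT_w^mu,v\rangle=\int g\sum_na_{n+m}b_n\,d\nu .\]
Hence \eqref{EqConv} holds $\nu$-almost everywhere. The marginals of $\nu$ are
absolutely continuous, so $\nu$ is carried by $X\times X$. This contradicts
Lemma~\ref{LemConv}.
\end{proof}

\section{Circle rotations}\label{SecRot}

Let $(q_n)$ be the denominators of the convergents of $\alpha$. We use the
following classical facts, for $n\ge2$. One has
\[\min_{0<k<q_n}\|k\alpha\|=\|q_{n-1}\alpha\|<1/q_n .\]
Any $q_n+q_{n-1}$ consecutive points of an orbit cut $\T$ into arcs of lengths
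$\|q_{n-1}\alpha\|$ and $\|q_n\alpha\|$. Finally, the Denjoy--Koksma inequality
\cite[Chapter~VI]{He} states that $|S_qh-q\int h|\le\operatorname{Var}h$ for
every denominator $q$ and every $h$ of bounded variation.

To a denominator $L=q_n$ with $n\ge2$ we associate the interval
\[J(L)=\big[-\tfrac12\|q_{n-1}\alpha\|,\ \tfrac12\|q_{n-1}\alpha\|\big).\]

\begin{lemma}\label{LemRot}
Let $J=J(L)$. Then $\Leb(J)\le1/L$, and along every orbit the time between two
consecutive visits to $J$ lies in $[L,2L]$. Moreover
$|\Theta_n\one_J(x,y)|\le8$ for all $n$, $x$ and $y$.
\end{lemma}

\begin{proof}
The first two assertions follow directly from the facts above. For the third,
let $q$ be the denominator preceding $L$. Since $\Leb(J)\equiv\pm q\alpha$
modulo $1$, we can write
\[\one_J-\Leb(J)=\pm\big(h(\cdot+q\alpha)-h\big),\]
where $h$ is a translate of the fractional part, of variation $2$. By
\eqref{EqShift} and the Denjoy--Koksma inequality,
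$|S_n\one_J-n\Leb(J)|\le4$ everywhere.
\end{proof}

We list the times at which the orbit of $x$ visits $J$ as
\[\dots<t_{-2}(x)<t_{-1}(x)<0\le t_1(x)<t_2(x)<\cdots.\]
Thus $|t_r(x)|\le2L|r|$. Also, $S_n\one_J(x)=0$ exactly when
$t_{-1}(x)<n\le t_1(x)$.

\section{Some couplings}\label{SecCoupl}

\subsection{Statement and ideas of proof}

From now on, arcs are of the form $[a,b)$, and a \emph{step function} is
constant on the arcs of some finite partition of $\T$. We put
$\eps_j=2^{-j-5}$ for $j\ge1$, so that $\sum\eps_j=1/32$.

Given denominators $L_1<L_2<\cdots$, we write $J_j=J(L_j)$ and
\[I_j=I_j(x,y)=\{n\in\Z:\ S_n\one_{J_j}(x)=S_n\one_{J_j}(y)=0\}.\]
The $I_j$ are nested intervals containing $0$, with $\#I_j\le2L_j$. They
exhaust $\Z$ unless one of the two orbits contains $0$.

\begin{proposition}\label{PropCoupl}
Let $(L_j^*)$ be any sequence of numbers. There are increasing denominators
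$L_j\ge L_j^*$, step functions $\ell_j$ with
$\one_{J_j}\le\ell_j\le2\cdot\one_{J_j}$, and a partial coupling $\nu$ of mass
at least $1/2$, such that for $\nu$-almost every $(x,y)$ and every $j\ge1$,
\begin{equation}\label{EqGain}
\Theta_n\ell_j(x,y)\ge\frac{\eps_j}{2}\Big(1+\log^+\frac{|n|}{2L_j}\Big)
\qquad\text{for all } n\in I_{j+1}\setminus I_j .
\end{equation}
\end{proposition}

We regard the value of $\ell_j$ as a label attached to each visit to $J_j$.
The proof alternates two operations. The first moves $y$ onto the forward orbit
of $x$. This makes the visits of $y$ to any much smaller interval come no later
than those of $x$. The second moves the points very slightly, so that the
labels of $y$ are larger than those of $x$ in the future and smaller in the
past.

Call a subset of $\T^2$ \emph{elementary} if it is a finite union of products
of arcs. The boundary of such a set lies in finitely many horizontal and
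vertical circles, so it is null for every partial coupling.

\subsection{Moving onto the forward orbit}

\begin{lemma}\label{LemForward}
Let $\nu$ be a partial coupling, $G$ an elementary set and $\eps>0$. There are
an integer $k_0$ and a partial coupling $\nu'$, carried by the circles
$\{y=x+k\alpha\}$ with $0\le k\le k_0$, such that $\nu'(G)\ge\nu(G)-\eps$.
\end{lemma}

\begin{proof}
Cut $\T$ into $M$ equal arcs. The squares $P\times P'$ which meet $G$ without
being contained in it lie in a bounded number of strips of width $1/M$. For
large $M$ their total $\nu$-measure is at most $\eps/2$.

For each square choose $k\ge0$ such that $P\cap(P'-k\alpha)$ has measure at
least $(1-\eps/2)/M$. Take Lebesgue measure on this set, multiply it by
$M\nu(P\times P')$, and push it forward by $x\mapsto(x,x+k\alpha)$. Let $\nu'$
be the sum of these measures. Its first marginal has density at most
$M\nu(P\times\T)\le1$ on $P$, and the second is bounded in the same way.
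Finally, $\nu'(P\times P')\ge(1-\eps/2)\nu(P\times P')$ for every square.
\end{proof}

\subsection{Changing the labels}

\begin{lemma}\label{LemLabels}
Let $\nu$ be a partial coupling, $G$ an elementary set, $J=J(L)$, $W\ge1$ an
integer and $0<\eps<1/12$. There are a step function $\ell$ with
$\one_J\le\ell\le2\cdot\one_J$ and a partial coupling $\nu'$ with the following
property. If $\xi_r(x)=\ell(x+t_r(x)\alpha)$, then the elementary set
\[D=\big\{(x,y):\ r\,(\xi_r(y)-\xi_r(x))\ge\eps\ \text{ for } 0<|r|\le W\big\}\]
satisfies $\nu'(G\cap D)\ge\nu(G)-13\eps$.
\end{lemma}

\begin{proof}
The set $D$ is elementary because each $\xi_r$ is a step function. Below,
vectors are indexed by $0<|r|\le W$.

\emph{Step 1: independent labels.} Let $\psi(t)=\sqrt2\sin(\pi(t-1))$ on
$[1,2]$ and $\psi=0$ elsewhere. Then $\int\psi^2=1$, $\int\psi\psi'=0$ and
$\int(\psi')^2=\pi^2$. Let $\Psi$ be the tensor product of $2W$ copies of
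$\psi$, and let $h=(2\eps/r)_r$. By the Cauchy--Schwarz inequality,
\[\tfrac12\big\|\Psi^2-\Psi(\cdot+h)^2\big\|_1\le\|\Psi-\Psi(\cdot+h)\|_2
\le\|h\cdot\nabla\Psi\|_2=\pi|h|\le\frac{2\pi^2}{\sqrt3}\,\eps\le12\eps .\]
The left side is a total variation distance. Hence there are random vectors
$\Xi$ and $\Xi'$, both with density $\Psi^2$, such that $\Xi'=\Xi+h$ with
probability at least $1-12\eps$.

Round every coordinate down to a multiple of $1/d$, where $d\ge W/\eps$ is an
integer. This changes each difference $\Xi_r'-\Xi_r$ by at most $\eps/|r|$. We
obtain a finitely supported probability $\mu$ on $[1,2]$, and a probability
$\kappa$ on pairs $(\mathbf a,\mathbf a')$ with both marginals equal to
$\mu^{\otimes2W}$, such that
\begin{equation}\label{EqKappa}
\kappa\big\{r(\mathbf a_r'-\mathbf a_r)\ge\eps\text{ for all }r\big\}
\ge1-12\eps .
\end{equation}

\emph{Step 2: realizing them along orbits.} Cut $J$ into arcs
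$\Delta_1,\dots,\Delta_M$ shorter than $\min_{0<k\le4LW}\|k\alpha\|$. For each
$x$, the points $x+t_r(x)\alpha$ then lie in pairwise distinct arcs
$\Delta_{i(r)}$. Choose a finite partition $\mathcal P$ of $\T$ into arcs such
that $G$ is a union of sets $P\times P'$ with $P,P'\in\mathcal P$, and such
that all $t_r$ and $i(r)$ are constant on each $P$.

Let $\zeta_1,\dots,\zeta_M$ be step functions on $\T$, with values in the
support of $\mu$, which are independent and of law $\mu$ under $\Leb$. For a
denominator $Q$, put $\ell(x)=\zeta_i(Qx)$ on $\Delta_i$, and $\ell=0$ outside
$J$. On $P$ we have
\[\xi_r(x)=\zeta_{i(r)}(Qx+t_rQ\alpha).\]
Let $Q\to\infty$. Then $\|Q\alpha\|\to0$, and the image of normalized Lebesgue
measure on $P$ under $x\mapsto Qx$ has density tending uniformly to $1$. So the
law of $\xi=(\xi_r)_r$ on $P$ tends to $\mu^{\otimes2W}$. Put
$P_{\mathbf a}=\{x\in P:\xi(x)=\mathbf a\}$, and fix $Q$ so large that
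\begin{equation}\label{EqLaw}
\Leb(P_{\mathbf a})\ge(1-\eps)\Leb(P)\,\mu^{\otimes2W}(\mathbf a)
\qquad\text{for all $P$ and $\mathbf a$.}
\end{equation}

\emph{Step 3: the new coupling.} Write $\mathrm m[A]$ for normalized Lebesgue
measure on $A$, and set
\[\nu'=(1-\eps)\sum_{P,P'\in\mathcal P}\
\sum_{(\mathbf a,\mathbf a')\in\operatorname{supp}\kappa}
\nu(P\times P')\,\kappa(\mathbf a,\mathbf a')\
\mathrm m[P_{\mathbf a}]\otimes\mathrm m[P'_{\mathbf a'}].\]
On $P_{\mathbf a}$ the first marginal is uniform, of mass
$(1-\eps)\nu(P\times\T)\mu^{\otimes2W}(\mathbf a)$. By \eqref{EqLaw} it is at
most $\Leb$, and the same holds for the second marginal. By \eqref{EqKappa},
$\nu'(G\cap D)\ge(1-\eps)(1-12\eps)\nu(G)\ge\nu(G)-13\eps$.
\end{proof}

\subsection{Proof of Proposition~\ref{PropCoupl}}

Once $L_j$ is chosen, define the elementary set
\[A_j=\big\{(x,y):\ \Theta_n\one_{J_j}(x,y)\ge0
\ \text{ for } |n|\le2L_je^{33/\eps_j}\big\}.\]
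Once $L_{j+1}$ and $\ell_j$ are chosen, let $D_j$ be the set $D$ of
Lemma~\ref{LemLabels} for $J=J_j$, $\ell=\ell_j$, $W=2L_{j+1}$ and
$\eps=\eps_j$. We construct by induction $L_1,\dots,L_j$,
$\ell_1,\dots,\ell_{j-1}$ and a partial coupling $\nu_j$ such that
\[\nu_j(G_j)\ge1-15\sum_{i<j}\eps_i,\qquad\text{where}\quad
G_j=\bigcap_{i\le j}A_i\cap\bigcap_{i<j}D_i .\]

For $j=1$, take any $L_1\ge L_1^*$ and let $\nu_1$ be Lebesgue measure on the
diagonal. Suppose that stage $j$ is done. Lemma~\ref{LemForward}, applied to
$\nu_j$, $G_j$ and $\eps_j$, gives $k_0$ and $\nu'$. Choose a denominator
\[L_{j+1}>\max(L_j,\ L_{j+1}^*,\ k_0/\eps_j).\]
Outside a set of measure at most $\eps_j$ we have
$S_{k_0}\one_{J_{j+1}}(x)=0$. For such $x$, identity \eqref{EqShift} shows that
$(x,x+k\alpha)\in A_{j+1}$ for $0\le k\le k_0$. Hence
\[\nu'(G_j\cap A_{j+1})\ge\nu_j(G_j)-2\eps_j .\]
Now apply Lemma~\ref{LemLabels} to $\nu'$ and $G_j\cap A_{j+1}$, with $J=J_j$,
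$W=2L_{j+1}$ and $\eps=\eps_j$. It provides $\ell_j$ and $\nu_{j+1}$, and
completes the induction.

Let $\nu_\infty$ be a weak-$*$ limit point of $(\nu_j)$. It is a partial
coupling. We have $\nu_i(G_j)\ge1/2$ for $i\ge j$, and the boundary of $G_j$ is
$\nu_\infty$-null, so $\nu_\infty(G_j)\ge1/2$. The sets $G_j$ decrease, so the
restriction $\nu$ of $\nu_\infty$ to $\bigcap_jG_j$ has mass at least $1/2$.

It remains to prove \eqref{EqGain} for $(x,y)\in A_j\cap D_j$. Let
$n\in I_{j+1}\setminus I_j$, and put $N_x=|S_n\one_{J_j}(x)|$ and
$N_y=|S_n\one_{J_j}(y)|$. Both numbers are at most $|n|\le W$. If $n>0$, let
$N=N_y$ and write
\[\Theta_n\ell_j=\sum_{r=1}^{N}\big(\xi_r(y)-\xi_r(x)\big)
+\Big[\sum_{r=1}^{N_y}\xi_r(x)-\sum_{r=1}^{N_x}\xi_r(x)\Big].\]
If $n<0$, let $N=N_x$ and write
\[\Theta_n\ell_j=\sum_{r=1}^{N}\big(\xi_{-r}(x)-\xi_{-r}(y)\big)
+\Big[\sum_{r=1}^{N_x}\xi_{-r}(y)-\sum_{r=1}^{N_y}\xi_{-r}(y)\Big].\]
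In both cases the first sum is at least $\eps_j\sum_{r=1}^N1/r$, because
$(x,y)\in D_j$. Put $\Lambda=\log^+(|n|/(2L_j))$. Lemma~\ref{LemRot} gives
$N+1>|n|/(2L_j)$, so $\sum_{r=1}^N1/r\ge\Lambda$.

\textbf{Case (1):} $\Lambda\le33/\eps_j$. Since $(x,y)\in A_j$, we have
$N=\max(N_x,N_y)$. So the bracket is nonnegative, and $N\ge1$ because
$n\notin I_j$. Thus $\Theta_n\ell_j\ge\eps_j\max(1,\Lambda)$.

\textbf{Case (2):} $\Lambda>33/\eps_j$. By Lemma~\ref{LemRot},
$|N_x-N_y|\le8$, so the bracket is at least $-16$. Thus
$\Theta_n\ell_j\ge\eps_j\Lambda-16\ge\frac12\eps_j\Lambda+\frac12$.

In either case \eqref{EqGain} follows. \qed

\section{Weights with one stopping point}\label{SecWeight}

\subsection{The construction}

Take $L_j$, $\ell_j$ and $\nu$ from Proposition~\ref{PropCoupl}. For each $j$,
cut $J_j$ into finitely many arcs $\Delta$ on which $\ell_j$ and the first
return time to $J_j$ are constant. Call these constants $\ell_\Delta\in[1,2]$
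and $r_\Delta\le2L_j$.

The closure of $J_{j+1}$ lies in the interior of $J_j$. By mollifying the
functions $\one_\Delta$ and cutting off near the ends of $J_j$, we get smooth
functions $\chi_\Delta\ge0$, supported in $J_j$, such that
\begin{itemize}
\item $\chi_j:=\sum_\Delta\chi_\Delta\le1$, and $\chi_j=1$ on $J_{j+1}$;
\item $\chi_\Delta=\one_\Delta$ for all $\Delta$ outside a set $Z_j$ with
$\Leb(Z_j)\le\eps_j/(5L_{j+1})$.
\end{itemize}

The remaining data are numbers $s_0\ge1,s_1,s_2,\dots$ with
\begin{equation}\label{EqGrowth}
s_j\ge360\,s_{j-1}/\eps_j\qquad(j\ge1),
\end{equation}
and a Borel function $f_0:\T\to[0,s_0]$. None of the objects above depends on
them. Put
\[B_j=s_jL_j,\qquad H_j=12s_{j-1}L_j,\qquad\text{so that}\quad
\tfrac12\eps_jB_j\ge15H_j .\]
We define $w_j=e^{-f_j}$ inductively by $w_0=e^{-f_0}$ and
\begin{equation}\label{EqDefW}
\tau_j=\sum_\Delta\chi_\Delta
\exp\big(S_{r_\Delta}f_{j-1}-B_j\ell_\Delta\big),\qquad
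w_j=w_{j-1}\,(1-\chi_j+\tau_j).
\end{equation}
In words, a visit to $J_j\setminus Z_j$ adds $B_j$ times its label to the
Birkhoff sum. It also subtracts everything that the earlier stages contribute
until the next visit.

\begin{lemma}\label{LemSize}
For every $j\ge1$,
\begin{enumerate}
\item $|S_nf_{j-1}|\le H_j$ for $|n|\le2L_j$;
\item $0\le f_j-f_{j-1}\le2B_j\one_{J_j}$, and $f_j\ge B_j/2$ on $J_{j+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume (2) for all $i<j$. In $2L_j$ consecutive steps an orbit visits $J_i$ at
most $3L_j/L_i$ times. So for $|n|\le2L_j$,
\[|S_nf_{j-1}|\le2L_js_0+6L_j\sum_{1\le i<j}s_i\le H_j,\]
which is (1). As $H_j\le B_j/2$, the exponentials in \eqref{EqDefW} lie in
$[e^{-2B_j},e^{-B_j/2}]$. The factor $1-\chi_j+\tau_j$ is a convex combination
of these exponentials and $1$. The coefficient of $1$ is $1$ outside $J_j$ and
$0$ on $J_{j+1}$. This gives (2).
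\end{proof}

Let $f=\lim f_j$ and $w=e^{-f}$. We have $f=f_j$ outside $J_{j+1}$. Therefore
$w$ vanishes only at $0$, it equals $w_0$ outside $J_1$, and (SH) holds.
Lemma~\ref{LemSize} also gives $0\le w_j-w\le e^{-B_j/2}$ for $j\ge1$. So $w$
is continuous whenever $f_0$ is.

\begin{proposition}\label{PropMain}
For this weight, $T_w$ has a transitive commutant.
\end{proposition}

\begin{proof}
Discard the pairs $(x,y)$ for which one of the two orbits contains $0$, or
visits some $Z_j$ at a time $|t|\le2L_{j+1}$. This removes $\nu$-measure at
most $2\sum\eps_j=1/16$. By Proposition~\ref{PropCrit}, it is enough to show
that every remaining pair which satisfies \eqref{EqGain} is dominated.

Let $z$ be $x$ or $y$. We first claim that
\begin{equation}\label{EqCohom}
|S_nf_j(z)-B_jS_n\ell_j(z)|\le H_j\qquad\text{for } |n|\le2L_{j+1}.
\end{equation}
Let $t<t'$ be consecutive visit times of $z$ to $J_j$, with $|t|\le2L_{j+1}$.
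Since $z+t\alpha\notin Z_j$, formula \eqref{EqDefW} gives
\[(f_j-f_{j-1})(z+t\alpha)=B_j\ell_j(z+t\alpha)
-\big(S_{t'}f_{j-1}(z)-S_tf_{j-1}(z)\big).\]
Write $n^*$ for the first visit time which is at least $n$. Summing over the
visits between $0$ and $n$, we obtain
\[S_nf_j(z)-B_jS_n\ell_j(z)
=S_{0^*}f_{j-1}(z)-\big(S_{n^*}f_{j-1}(z)-S_nf_{j-1}(z)\big).\]
By Lemma~\ref{LemSize}(1), the right side is a difference of two numbers in
$[0,H_j]$. This proves \eqref{EqCohom}.

For $n\in I_{j+1}$ we have $S_nf(z)=S_nf_j(z)$. So if
$n\in I_{j+1}\setminus I_j$, then \eqref{EqGain} and \eqref{EqCohom} yield
\[\Theta_nf(x,y)\ge15H_j\Big(1+\log^+\frac{|n|}{2L_j}\Big)-2H_j
\ge12H_j+4\log(1+|n|).\]
The last step uses $\log(1+|n|)\le\log(4L_j)+\log^+(|n|/(2L_j))$ and
$4\log(4L_j)\le H_j$.

Now fix $j$. Every $n\notin I_j$ belongs to $I_{i+1}\setminus I_i$ for some
$i\ge j$, and $H_i\ge H_j$. Hence \eqref{EqOut} holds with $I=I_j$ and
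$H=H_j$. For $n\in I_j$ we have $S_nf(z)=S_nf_{j-1}(z)$, so \eqref{EqIn}
follows from Lemma~\ref{LemSize}(1). Finally $\#I_j\le2L_j\le H_j$ and
$\#I_j\to\infty$. The pair is dominated.
\end{proof}

\subsection{Proof of Theorems \ref{ThSmooth}, \ref{ThSharp} and \ref{ThBishop}}

In view of Proposition~\ref{PropMain}, we only have to choose the parameters.

\begin{proof}[Proof of Theorem~\ref{ThSmooth}]
Take $f_0=0$ and $s_0=1$, so that every $w_j$ is smooth. Fix the $L_j$, the
$\ell_j$ and the cut-off functions first. We use the submultiplicative norms
$\|h\|_{C^j}=\sum_{i\le j}\|h^{(i)}\|_\infty/i!$. When $s_1,\dots,s_{j-1}$ are
fixed and $s_j\to\infty$, formula \eqref{EqDefW} shows that $\tau_j\to0$ in
$C^j$. So we can choose the $s_j$ successively, subject to \eqref{EqGrowth},
with
\[\|\tau_j\|_{C^j}\le1\qquad\text{and}\qquad
\|w_{j-1}\tau_j\|_{C^j}\big(1+\|\chi_{j+1}\|_{C^j}\big)\le2^{-j}.\]
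The function $\tau_{j+1}-\chi_{j+1}$ vanishes outside $J_{j+1}$, and
$\chi_j=1$ on $J_{j+1}$. Therefore
\[w_{j+1}-w_j=w_{j-1}\tau_j\,(\tau_{j+1}-\chi_{j+1}),\]
and $\|w_{j+1}-w_j\|_{C^j}\le2^{-j}$. Hence $w\in C^\infty(\T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThSharp}]
Take $f_0=0$ and $s_0=1$. This time fix the $s_j$ first, with equality in
\eqref{EqGrowth}. Then choose $L_j^*$ such that $\Phi(4s_jL)/L\le2^{-j}$ for
all $L\ge L_j^*$. The resulting weight is continuous. On
$J_j\setminus J_{j+1}$ we have $f\le2\sum_{i\le j}B_i\le4s_jL_j$. Since
$\Leb(J_j)\le1/L_j$,
\[\int_\T\Phi(f)\le\Phi(0)+\sum_{j\ge1}\frac{\Phi(4s_jL_j)}{L_j}<\infty.
\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThBishop}]
Translating a weight conjugates the operator by an isometry, so we may place
the stopping point at $\delta/2$ instead of $0$. Start from
$w_0(x)=\max(x,\delta)$ on $[0,1)$, with $s_0=1+|\log\delta|$. Take $L_1^*$ so
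large that $J_1+\delta/2\subset(0,\delta)$. Then $0\le w\le w_0$, with $w=w_0$
outside $(0,\delta)$.
\end{proof}

\end{document}
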